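# Proof of a Single Ground State Pair in the Two-Dimensional Ising Spin Glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state of the two-dimensional Ising spin glass with Gaussian interactions in zero field becomes independent of the boundary conditions, even if these are chosen with full knowledge of the interactions. The probability that *some* change of the boundary of a square of size $L$ alters the relative orientation of the central spins is at most $CL^{-\lambda}$, with $\lambda>0$. Consequently the infinite lattice has, with probability one, exactly two ground states, related by reversing all spins. The proof also covers other smooth symmetric log-concave distributions. Our exponent is not sharp.

---

It is still disputed how many ground states a short range spin glass has. Parisi's solution of the infinite range model [1] has many states not related by symmetry. The droplet model [2] predicts a single pair. The two pictures can be told apart by watching a fixed group of spins while a distant boundary is changed.

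Palassini and Young [3] carried out this test numerically in two dimensions, for antiperiodic and random changes of the boundary. They found that the probability of a change at the center decays with an exponent $0.70\pm0.08$, and other simulations [4] support the same picture. They left open what happens when many boundary conditions are tried on one sample, or when the boundary is correlated with the bonds in the bulk.

Published rigorous results on the plane concern boundary conditions that do not depend on the bonds. Newman and Stein showed that two ground states drawn from the periodic metastate differ by at most one domain wall [5], and recently that translation covariant metastates are supported on a single pair [6]. On the half-plane, uniqueness was proved for a metastate [7], and the total number of ground states was shown to be two or infinite [8]. These results give no rate, and they do not exclude ground states that only specially chosen boundaries produce. Here we treat all boundary conditions at once and obtain a power law.

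The Hamiltonian is

$$
{\cal H}=-\sum_{\langle i,j\rangle}J_{ij}S_iS_j ,\tag{1}
$$

with $S_i=\pm1$ on the square lattice. The $J_{ij}$ are independent with density $\phi(|J|)/2$, where $\phi$ is positive, continuously differentiable, strictly decreasing and log-concave on $[0,\infty)$. The Gaussian is the main example. Distances are in the maximum norm, and $B_r(x)$ is the square of radius $r$ about $x$. Let $p(L)$ be the probability that there exist two assignments of the boundary spins of $B_L$ whose ground states give different values to $S_iS_j$ on a given bond at the origin.

**Theorem.** *There are constants $C,\lambda>0$ such that $p(L)\le CL^{-\lambda}$.*

By a union bound, all boundary conditions give the same state in $B_{L^{\lambda/3}}$, up to reversal, with probability $1-O(L^{-\lambda/3})$. An infinite volume ground state is a ground state of every square for its own boundary spins. So **almost surely there is exactly one pair of ground states**, and every sequence of finite volume ground state pairs converges to it.

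The proof has three stages.

1. We find closed walks of very low energy in a reference ground state, at all places and scales (Lemmas 1–7).
2. We show that a second ground state with a large excess energy must differ from the reference along many nearly free domain walls (Lemmas 8–10).
3. If many such walls are likely, convexity puts nearly free paths in every position and direction (Lemma 11). These force a wall through the origin to be nearly free as well, which is improbable.

We take $L$ large and round lengths to integers. We write $X\lesssim Y$, or $X\le\tilde O(Y)$, for $X\le(\log L)^CY$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability smaller than every power of $L$. A *path* repeats no edge, while a *walk* may.

We work on the dual lattice, as is usual for planar ground states [9]. Call edge weights on a finite graph *stable* if no cycle has negative total weight. Among the configurations obtained from $J$ by reversing the signs on a subgraph with even degrees, almost surely exactly one is stable, namely the one with the largest sum. Call it $w$. These reversals preserve the law of $J$, so $w$ has the law of $J$ conditioned on the convex cone of stable weights.

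The set $A=\{w<0\}$ is the shortest *$T$-join* for the lengths $|J_e|$. That is, it is the shortest edge set whose vertices of odd degree are the frustrated plaquettes $T$. Here $T$ is a uniformly random even set, independent of the lengths.

Our reference state is $w$ on the dual torus of side $100L$. Let $\Lambda$ be the dual square $B_L$. A *competitor* is a stable $w'$ on $\Lambda$, with $|w'|=|w|$ and $A'=\{w'<0\}$, such that $A\triangle A'$ has even degree at interior vertices. Any ground state of a slightly larger square gives the competitor $J_{ij}S_iS_j$.

It therefore suffices to bound the probability that the central edge $e_0$ lies in $A\triangle A'$ for some competitor. Almost surely no signed sum of the $|J_e|$ vanishes. Then $A\triangle A'$ has no cycle, and it splits into edge-disjoint paths ending on the boundary, the *domain walls*.

**Lemma 1.** *Let $\Phi$ be a concave function of $w$, and let $a>0$. If $P(\Phi\le a)\ge p$ and $P(\Phi<-a)\le p/2$, then $\Phi\lesssim a/p$ w.o.p.*

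*Proof.* Marginals of log-concave functions are log-concave [10], so $G(t)=P(\Phi\ge t)$ is log-concave. Since $G(-a)\ge1-p/2$ and $G(2a)\le1-p$, we get $G(ka)\le e^{-p(k-2)/6}$ for $k\ge2$. ∎

Next we couple joins to the algorithm of Chu, Liu and Edmonds [11] for minimal arborescences, whose random version was studied by Ray and Sen [12]. Take any finite connected multigraph. Let each edge $e=uv$ have a smooth strictly decreasing density $\phi_e$, with tail $F_e$. Independently for each edge, take two directed weights with

$$
P(a_{uv}>x,\ a_{vu}>y)=F_e(x+y).\tag{2}
$$

Initially each vertex is a *cluster*. A cluster $U$ grows for a *duration* $y_U$, equal to the smallest weight pointing out of it. This amount is subtracted from all those weights, and the one that reaches zero becomes the *arrow* of $U$. When arrows form a cycle, the clusters on it become the *children* of a new cluster, which grows in turn. We stop when one cluster remains.

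Distinct cycles are disjoint, so the order of these operations does not matter. In particular, a cluster and its internal structure are determined by the weights pointing out of its vertices.

The *exploration* from $x$ grows $x$, follows its arrow, grows the vertex reached, and so on, growing the new cluster whenever a cycle closes. Its *trace* is the set of visited vertices. Once it enters a cluster, it completes that cluster before leaving. Put

$$
t_U=-\sum_{U'\supseteq U}y_{U'},\qquad g(v)=t_{\{v\}},\qquad \tau(u,v)=\sum_{U\ni u,\ U\not\ni v}y_U,
$$

and $\ell_e=\tau(u,v)+\tau(v,u)$ for $e=uv$. We call $t_U$ the birth level of $U$.

A cycle is either *proper* or a *double* edge carrying two arrows. A given outcome occurs exactly when $a_{uv}\ge\tau(u,v)$ on all edges, with equality on its arrows. Its density in the durations is therefore

$$
\prod_{\text{no arrow}}F_e(\ell_e)\prod_{\text{one arrow}}\phi_e(\ell_e)\prod_{\text{double}}|\phi_e'(\ell_e)|.\tag{3}
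$$

Call the outcome without orientations the *skeleton*. Given the skeleton, the proper cycles are oriented by independent fair coins, and the two remainders $a_{uv}-\tau(u,v)$ on each edge are exchangeable.

Now *mark* a uniformly random odd subset of each proper cycle, independently, and call the other edges with arrows *steep*. Put $j_e=\ell_e$ on marked edges and $j_e=|g(u)-g(v)|$ on steep edges. On the remaining edges sample $j_e$ from $\phi_e$ conditioned to exceed $\ell_e$. Let $T^*$ be the set of all vertices, with membership toggled once for each steep edge at its endpoint of larger $g$.

**Lemma 2.** *The $j_e$ are independent with densities $\phi_e$, and $T^*$ is a uniformly random odd set independent of them. The shortest $(T^*\triangle\{x\})$-join $A_x$ has length $g(x)+{\rm const}$.*

*Proof.* Replace each steep edge $uv$ by two arms of lengths $\tau(u,v)$ and $\tau(v,u)$ meeting at a new vertex, and require odd degree at every vertex but $x$. Exactly one of the two arms is used, so this problem is equivalent to the stated one. Each cluster, with its internal new vertices, has odd size. A join must thus leave every cluster not containing $x$, and has length at least $\sum_{U\not\ni x}y_U$.

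The following join attains this bound. Give the top cluster the *base* $x$. In a cluster with a given base, remove the child containing the base, which inherits it. Match the other children and the new vertices consecutively along the cycle. The matched edge of a child is its *exit*, and the endpoint of that edge in the child is its base. The removed child keeps the exit of its parent. Continuing recursively proves the second claim.

For the first claim, let there be $n$ vertices and $q$ cycles. Summing (3) over orientations and including the probability of the marks gives a factor $2^{q+1-n}$. Consider the linear map from the durations to the $j_e$ of marked and steep edges and the $\ell_e$ of double edges. It is block triangular, with one block of determinant $\pm2$ per cycle. So each type of marked skeleton contributes to the density of $(j,T^*)$ the amount

$$
2^{1-n}\prod_{\text{not steep}}\phi_e(j_e)\int\prod_{\text{steep, one arrow}}\phi_e(\ell_e)\prod_{\text{double}}|\phi_e'(\ell_e)|\,d\ell_e .\tag{4}
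$$

By the second claim, $(j,T^*)$ determines $g$ up to a constant, and hence determines the steep edges. Give these edges independent variables $\xi_e\ge j_e$ with $P(\xi_e>x)=\phi_e(x)/\phi_e(j_e)$, and put $\xi_e=j_e$ elsewhere. Then (4) equals $2^{1-n}\prod_e\phi_e(j_e)$ times a probability. It is the probability that, for some allowed durations, $\xi_e=\ell_e$ on double edges and $\xi_e>\ell_e$ on the other steep edges.

These events are disjoint for different types, because $\xi$ determines the skeleton as follows. Among edges joining different clusters already found, those minimizing $\xi_e+g(u)+g(v)$ are the double edge, or the marked edges, of the next cycle to be born. In the latter case this is the only cycle that they and the steep edges form on the current clusters. Indeed, any such cycle contains all edges of the cycle of the smallest cluster that includes it.

The density of $(j,T^*)$ is thus at most $2^{1-n}\prod_e\phi_e(j_e)$. Both have total mass one, so they are equal. ∎

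Let $w$ be the stable weights belonging to $A_x$. The construction gives, for any walk $W$,

$$
w(W)\ge\sum_Uy_U\,[\,n_U(W)-2n_U^*(W)\,].\tag{5}
$$

Here $n_U$ counts crossings of the boundary of $U$, and $n_U^*$ counts those along its exit. Equality holds if $W$ uses only marked and steep edges.

The *route* $\pi(v,x)=A_v\triangle A_x$ is a path of weight $g(v)-g(x)$, and it is built recursively. In the smallest cluster containing $v$ and $x$, take the arc between their children that has an even number of marks. Then fill in each child on the arc with a route. A route therefore visits each cluster in at most one stretch.

The *directed route* is built in the same way, but follows the orientation of each cycle. Given the skeleton, both kinds of route choose their arcs by independent fair coins.

Now contract two disjoint sets $X$ and $Y$ to single vertices. Then $\tau(X,Y)$ is the time for which the cluster of $X$ grows before its exploration hits $Y$, so it decreases when $Y$ is enlarged. Each arrow emitted by this cluster starts an *excursion*, which ends on returning or on hitting $Y$.

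Let $\nu$ be the initial rate of excursions that hit $Y$, so that $P(\tau(X,Y)\le t)\sim\nu t$ as $t\to0$. Such an excursion is a chain of clusters, and its rate has the density (3) over the edges involved. Reversing the chain therefore leaves its rate unchanged.

**Lemma 3.** *The variables $\tau=\tau(X,Y)$, $\tau(Y,X)$ and $|g(X)-g(Y)|$ have the same law. If the $\phi_e$ are log-concave, then $P(\tau>t)\le e^{-\nu t}$ and $E\tau\ge1/(3\nu)$.*

*Proof.* Let $d=g(Y)-g(X)$. Add an edge between $X$ and $Y$ with an exponential density of rate $\alpha$. The directed route from $X$ to $Y$ is this edge exactly when its weight is below $\tau$. By Lemma 2, the route is this edge exactly when its length is below $|d|$. Hence $Ee^{-\alpha\tau}=Ee^{-\alpha|d|}$ for all $\alpha>0$.

The variable $d$ is symmetric, as is seen by toggling $X$ and $Y$ in $T^*$. It is also the least stable weight of a path from $X$ to $Y$, and so is concave in these weights. Thus $P(d>t)$ is log-concave, and lies below its tangent $\frac12e^{-\nu t}$ at zero. This gives $2-e^{\nu t}\le P(\tau>t)\le e^{-\nu t}$. ∎

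We return to the torus with $\phi_e=\phi$, and call weights with the law (2) *fresh*. An edge that has lost a total amount $x$ without becoming an arrow carries a pair of the form (2), with density proportional to $\phi(x+\cdot)$. By log-concavity its weights are stochastically smaller than fresh ones.

Call a random set $Z$ *settled* if, given what has been revealed, the following hold:

- The edges not contained in $Z$ are independent.
- Those disjoint from $Z$ are fresh.
- The weights pointing into $Z$ are stochastically smaller than fresh ones.

The trace of an exploration is settled. Given a settled set, we can couple edge by edge with a fresh field, so that an exploration follows the fresh one until it hits $Z$, and hits $Z$ no later.

**Lemma 4.** *Let $Z$ be settled and contain a path from $x_0$ to distance $s$. Let $x_0,\dots,x_k$ have steps of length $s$ along the axes. With conditional probability at least $8^{-3k}$, we can reveal a set $Z'$ such that:*

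- *$Z\cup Z'$ is settled.*
- *$Z'$ is a union of connected sets, the $i$th lying in $B_{7s}(x_i)$ and containing $x_i$ and $x_{i+1}$.*
- *An exploration from $Z'$ stays in $Z'$ until it hits $Z$, and forms only clusters of diameter at most $14s$.*

*Proof.* Suppose a path in $B_d(x)$ joins points on two different mirror lines of the lattice through $x$. Its eight images under the symmetries fixing $x$ then contain a circuit around $x$, or pass through $x$. By symmetry, a fresh exploration from $x$ hits the path before leaving $B_d(x)$ with probability at least $1/8$.

Use a fresh field coupled as above. Take a path in $Z\cap B_s(x_0)$ from $x_0$ to, say, $x_0+(s,t)$. Explore successively from $x_0+(s,0)$, from one of $x_0\pm(0,s)$, and from $x_0-(s,0)$, each time stopping on the set already built. Each starting point sees two earlier points on different mirror lines. With probability at least $8^{-3}$, the resulting connected set lies in $B_{7s}(x_0)$ and contains $x_1$. Add it to $Z$ and repeat. ∎

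We call $Z'$ a *channel* draining to $Z$, and a circuit in it a *moat*.

A *ring* of radius $r$ and width $\delta$ about $x$ is a cluster lying within $\delta r$ of $\partial B_r(x)$, whose children have diameter at most $\delta r$ and whose cycle winds once around $x$.

**Lemma 5.** *For each small $\delta>0$ and all large $r$, such a ring exists with probability at least $c(\delta)>0$.*

*Proof.* Put $\rho=\delta r/100$ and $s=\rho/1000$. Center all squares at the midpoint $o$ of a side of $\partial B_r(x)$. Explore from $o$ until $B_s$ is left, and call the trace $Z$. With probability $c>0$ there is a channel in $B_\rho$, draining to $Z$, with a moat at radius $\rho/2$.

The continued exploration must touch this moat. Whenever it touches the channel it is carried back to a visited vertex, and all visited vertices outside $Z$ merge into one cluster meeting $Z$. So with probability $c$ the exploration reaches a stage at which:

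- the growing cluster $U$ lies in $B_\rho$, meets $B_{s+1}$ and leaves $B_{\rho/3}$;
- the rest of the trace, $N$, lies in $B_{s+1}$.

Condition only on the exploration up to the first such stage. Let $\zeta$ be the further growth time until an excursion leaves $B_{2\rho}$. Treating $N$ as part of $U$ can only shorten this time. Indeed, the delay between the absorption of a vertex and the firing of each of its outgoing edges is the same in both processes.

By Lemma 3, $\tau(U\cup N,B_{2\rho}^c)$ has the law of $\tau(B_{2\rho}^c,U\cup N)$. The latter is at least $\tau(B_{2\rho}^c,B_{\rho+1})$, which involves only fresh edges. Hence $E\zeta\ge1/(3\nu)$, where $\nu$ is the fresh excursion rate between $B_{\rho+1}$ and $B_{2\rho}^c$.

We claim that at each moment before $\zeta$, excursions creating a ring occur at rate at least $c(\delta)\nu$. Such an excursion leaves $B_{2\rho}$, so its probability is then at least $c(\delta)\nu E\zeta\ge c(\delta)/3$, as required.

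Up to a symmetry, the current cluster $U$ meets the columns at distances $\rho/8$ and $\rho/4$ to the right of $o$. Let $B'$ be a translate of $B_{\rho+1}$ centered in the first column at height $10\rho$. Let $D$ be the concentric square of radius $2\rho$, together with a vertical strip of half-width $8s$ joining it to $U$.

With probability $c$, the region $D$ contains a channel draining to $U$ with a moat around $B'$. Therefore excursions from $B'$ that reach $U$ within $D$ have rate at least $c\nu$. By reversal, so do excursions from $U$ that reach $B'$ within $D$.

Now take instead a channel that starts from $U$ in the second column, leaves $B_{2\rho}$ downward, and goes once around the annulus. Let it end by crossing the strip at height $5\rho$, and otherwise avoid $D$, $N$ and itself. It exists with probability $c(\delta)$, and by the coupling it catches all these excursions. A caught excursion is carried around the annulus back to $U$. It closes a cycle whose children have diameter at most $20\rho$. ∎

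**Lemma 6.** *There is $\eta\in(0,1)$ such that, with $\epsilon_r=r^{-\eta}$, the following holds w.o.p. when $r\le L/10$ is at least a fixed power of $L$. Let $B$ be a square of radius $r$ and $v$ a vertex within $50r$ of it. The clusters that contain $v$, avoid $B$ and have diameter at least $r$ have total duration at most $\epsilon_r$.*

*Proof.* Explore from $v$ until its cluster $U$ has diameter at least $r$. If $U$ avoids $B$, the duration in question is $\tau(U,B)$, which has the law of $\tau(B,U)$. This is stochastically smaller than the fresh variable $\tau=\tau(B,Y)$, where $Y\subset U$ is a path of diameter $r$ near $v$. By Lemma 3 it suffices to show that $E\tau^2\le Cr^{-\gamma}$ for some $\gamma>0$, and to take $\eta<\gamma/2$.

There are $r$ edge-disjoint L-shaped paths of length at most $Cr$ from $B$ to $Y$. Let $\theta$ be the unit flow that sends $1/r$ along each, and put $M=\sum_e\theta_e(a_{uv}-a_{vu})$. Given the skeleton, $M$ has mean $g(Y)-g(B)=\tau-\tau(Y,B)$. Lemma 3 then gives

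$$
E[\tau M]=\tfrac12E[(\tau-\tau(Y,B))^2]=\tfrac12E\tau^2 .
$$

Suppose an algorithm determines $\tau$, and reads edge $e$ with probability $q_e$. As in Ref. [13], unread edges contribute nothing to $E[\tau M]$, and the terms that are read are orthogonal. Cauchy–Schwarz gives $E\tau^2\le C\sum_e\theta_e^2q_e$.

Our algorithm explores from $B$ until it hits $Y$. Whenever a cluster is completed, it discards each component of the complement that meets neither $B$ nor $Y$. Excursions into such a component return without affecting anything else, so $\tau$ is unchanged.

Let $d=\min(r,{\rm dist}(e,B))$. If a ring of radius less than $d/4$ surrounds $e$, then $e$ is not read: the exploration either hits $Y$ within the ring, or completes the ring and discards its interior. Rings at different dyadic scales are independent, so Lemma 5 gives $q_e\le Cd^{-\gamma}$ for some $\gamma\in(0,1)$. Hence $\sum_e\theta_e^2q_e\le Cr^{-\gamma}$. ∎

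Set $\kappa=\eta/100$. From now on $r$ ranges over $L^{\kappa^4}\le r\le L/\log^3L$. A walk is *$r$-simple* if none of its subwalks of diameter less than $r$ repeats an edge.

Let $u_1,u_2,u_3$ be the points $(10r,0)$, $(0,10r)$ and $(-10r,0)$. Let ${\cal D}$ be the $\delta r$-neighborhood of $\partial B_{20r}$, of the three squares $\partial B_{2r}(u_i)$, and of the three axis segments joining them to $\partial B_{20r}$. Its area is at most $C\delta r^2$.

Fix two of the three small annuli. A *dumbbell* is a closed walk $O_1QO_2\bar Q$ in ${\cal D}$, the bar denoting reversal, with these properties:

- $Q$ is a path, and $O_1,O_2$ are closed walks winding around the two annuli.
- Two points $p_1\in O_1$ and $p_2\in O_2$ divide the walk into two paths.
- If an edge is traversed twice, each of the two stretches between the traversals contains a circuit around one of these annuli, within that annulus.

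In particular, a dumbbell is $r$-simple.

**Lemma 7.** *For each small $\delta$ and each $r$, the pair of annuli can be chosen so that w.o.p. every translate of ${\cal D}$ contains a dumbbell $W$ with $w(W)\lesssim\epsilon_r$.*

*Proof.* The least weight $\Phi$ of a dumbbell is concave in $w$. By Lemma 1 and translation invariance, it suffices to show that $\Phi\ge-8\epsilon_r$ w.o.p., and that $\Phi\le4\epsilon_r$ with probability at least $c(\delta)$. By Lemma 2 we may take $A=A_x$ for a fixed $x$ outside $B_{30r}$.

A cluster contributes negatively to (5) only if $W$ crosses its boundary exactly twice, both times along the exit. It then contains one of the two resulting stretches and avoids the other. So it has diameter at least $r$, contains $p_1$ or $p_2$, and avoids one of the two squares $B_r(u_i)$. Lemma 6 gives the lower bound.

For the upper bound, condition on the outermost ring $U_0$ of radius $20r$ and width $\delta/10$. Rings of these dimensions are disjoint, and being outermost does not involve edges touching the enclosed region. The complement of that region is therefore settled.

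With probability $c(\delta)$ there are three channels draining to $U_0$ along the three segments, with moats of radius $(2+\delta/2)r$ about the $u_i$. Independently, with probability $c(\delta)$, there are rings $U_i$ of radius $2r$ and width $\delta/10$ inside the moats. The directed routes from the $U_i$ to a vertex of $U_0$, stopped on entering $U_0$, then lie in three disjoint parts of ${\cal D}$. They end in three different children of $U_0$.

Disjoint directed routes use different cycles, since two that use the same cycle share an arrow. Given the skeleton, each such triple is therefore equally likely for the routes defined by the marks. So those routes have the same property with probability $c(\delta)$. They are also the initial parts of the routes to $x$, because a route from $U_0$ to $x$ never enters the enclosed region.

At least two of the three children, say those reached from $U_1$ and $U_2$, do not contain the base of $U_0$. The marks on the cycle of $U_0$ have not yet been used. They direct the exits of the children other than the base child by independent fair coins. With probability $1/4$, the two exits point toward each other along the arc that avoids the base child.

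Let $b_i$ be the base of $U_i$, and let $c_i$ be the base of the child that it reaches. Let $Q$ follow the route from $b_1$ to $c_1$, then that arc to $c_2$, and then the route back to $b_2$. Let $O_i$ go from $b_i$ once around the cycle of $U_i$, using routes inside the children. This gives a dumbbell.

Passing through a child between its exit and another edge contributes zero to (5). Hence

$$
w(O_i)=2[t_{U_i}-g(b_i)],\qquad w(Q)=g(b_1)+g(b_2)-2t_{U_0}.
$$

The total weight is $2(t_{U_1}-t_{U_0})+2(t_{U_2}-t_{U_0})$. A cluster that contains $U_0$ and meets $B_r(u_i)$ contains $U_i$, so Lemma 6 bounds the total by $4\epsilon_r$. Finally, fix the most likely pair of annuli. ∎

Let ${\cal G}$ be the event that the conclusion of Lemma 7 holds for all $r$, that $\max|w_e|\le\log^2L$, and that no signed sum of weights vanishes. We assume ${\cal G}$ from now on. All walks and squares below lie in $B_{L/2}$.

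We now compare $w$ with a competitor. Regard each edge of $\Lambda$ as a segment of length $|w_e|$. Let $h'(x)$ be the least $w'$-weight of a path from a fixed corner $o$ to the point $x$. This function is continuous with slopes $\pm1$.

We use a theorem of Sebő [14]: *for all but finitely many $t$, a component of $\{h'<t\}$ has exactly one boundary point in $A'$ if it does not contain $o$, and none if it does.* It is stated there for bipartite graphs with stable weights $\pm1$. Our version follows by rational approximation and subdivision.

Extend $h'$ to each face as a cone with a high apex, and let it increase radially outside $\Lambda$. The components of its regular level sets are disjoint Jordan curves, which we call *contours*. Each contains at most one point of $A'$. Let $\mu'$ be the measure on contours given by $dt$ times counting measure. If $n_\sigma$ counts crossings of the contour $\sigma$, then for every walk $X$,

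$$
w(X)=\int[\,n_\sigma(X)-2n_\sigma(X\cap A)\,]\,d\mu'(\sigma).\tag{6}
$$

The same formula holds for $w'$ with $A'$ in place of $A$.

Summed over sublevel components, that formula shows that an optimal path from $o$ enters the component containing its endpoint only at the point of $A'$. So a contour not enclosing $o$ has one point of $A'$ if $h'$ is lower on its inner side, and none otherwise. We write ${\rm sgn}\,\sigma=-1$ and $+1$ in these two cases.

We measure the excess energy in a region $D$ by

$$
z(D)=\int(|\sigma\cap A\cap D|-1)_+\,d\mu'(\sigma).
$$

If each point lies in at most $k$ of the sets $D_i$, then $\sum_iz(D_i)\le kz(\bigcup_iD_i)$. For $w'=w$ we drop the primes, and then $z=0$.

At scale $r$, a contour is *small* if its diameter is less than $r/4$, and *large* otherwise. A point is *exposed* if no small contour encloses it. Interiors of contours are nested or disjoint, so every continuum of diameter at least $r/4$ contains an exposed point. For a square $b$, let $b^*$ be the concentric square that is larger by a factor $\log^2L$.

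**Lemma 8.** *For every competitor and every square $b$ of radius $r$, the large contours meeting $b$ have $\mu'$-measure $V(b)\lesssim\epsilon_r+z(b^*)$.*

*Proof.* Apply (6) to the dumbbells of Lemma 7, and average over translates centered within $20r$ of the center of $b$.

A passage through the interior of a small contour enters and leaves at different points, since the walk is $r$-simple. It contributes negatively only if both points lie in $A$. So small contours contribute at least $-Cz(50b)$.

A large contour meeting $b$ has two points near $b$ at distance $r/8$ from each other. For a fraction $c>0$ of the translates, independent of $\delta$, these lie on opposite sides of the first annulus, so that the dumbbell crosses the contour. On the other hand, any given point lies in only a fraction $C\delta$ of the translates of ${\cal D}$. Therefore

$$
cV(b)\le\tilde O(\epsilon_r)+Cz(50b)+C\delta\max_{b'}V(b'),
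$$

where $b'$ ranges over squares of radius $r$ within distance $50r$. Fix $\delta$ so that $C\delta\le c/2$, and iterate $O(\log L)$ times. The last term becomes negligible because $V\le L^3$. ∎

Apply this with $w'=w$. Near any point, take an exposed point at each dyadic scale above $r$, and chain these together. It follows that the large contours separating any two points have $\mu$-measure $\tilde O(\epsilon_r)$. After adding a constant to $h$, we have $|h|\lesssim\epsilon_r$ at all exposed points, for every $r$. Up to $\tilde O(\epsilon_r)$, the value $h(u)$ is then the integral of ${\rm sgn}\,\sigma$ over the small contours enclosing $u$.

Call a walk *admissible* if it is $r/2$-simple, has diameter at least $r$, and is a concatenation of at most 30 paths. Let $X$, from $u$ to $v$, be an arc of an admissible walk that contains an exposed point. Then (6) gives

$$
{\rm ex}(X):=w(X)-h(u)-h(v)\ \ge\int_{\rm small}e_\sigma(X)\,d\mu-\tilde O(\epsilon_r),\tag{7}
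$$

where

$$
e_\sigma(X)=n_\sigma(X)-2n_\sigma(X\cap A)-{\rm sgn}\,\sigma\cdot\#\{\text{ends of $X$ inside }\sigma\}.
$$

Here large contours are handled path by path, since one can contribute negatively only if it separates the ends of that path.

Each $e_\sigma$ is a nonnegative integer. If it vanishes and $\sigma$ encloses no end, then every passage through the interior uses the point of $A$ on $\sigma$. If also ${\rm sgn}\,\sigma=+1$, there is no passage at all. In particular, (7) shows that closed admissible walks have weight at least $-\tilde O(\epsilon_r)$.

**Lemma 9.** *Let $\Gamma$ be a path from $u$ to $v$ with ${\rm ex}(\Gamma)\le a$, where $a\ge\epsilon_r$. Suppose it meets a dumbbell $W$ from Lemma 7, and both its ends are at distance at least $r$ from $W$. Then there is an admissible walk $Y$ in $\Gamma\cup W$ from $u$ to $u$, made of at most 10 paths, with $w(Y)\le2h(u)+\tilde O(a)$. It begins by following $\Gamma$ to $W$, and ends by retracing this part.*

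*Proof.* By (7) there is a regular level $t<0$, with $|t|\lesssim a$, such that:

- all components of $\{h<t\}$ near $W$ are bounded by small contours;
- $e_\sigma(\Gamma)=e_\sigma(W)=0$ for all small contours at level $t$.

If $\Gamma$ and $W$ meet in such a component, both pass through its point of $A$. So there is a first point $x$ of $\Gamma$ on $W$ with $h(x)\ge t$. If there are earlier common points, they all lie in one component, which $\Gamma$ leaves at $x$.

Follow $\Gamma$ to $x$ and continue along $W$, leaving this component if there is one. The result is $r/2$-simple, since $W$ cannot reenter the component without using $x$ again. Continue until the bar $Q$ has been traversed completely, go around the loop at its end, and retrace the way to $u$. This is $Y$.

Applying (7) to $W$, viewed as a walk from $x$ to $x$, gives $h(x)\lesssim\epsilon_r$. So $|h(x)|\lesssim a$. Applying (7) to the rest of $\Gamma$ gives $w(\Gamma[u,x])\le h(u)+\tilde O(a)$.

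The remainder of $Y$ is a bounded number of arcs of $W$, whose ends are $x$ or an exposed point of $Q$. Each has weight at most $\tilde O(a)$, by (7) applied to the complementary arc. ∎

We use this in two ways. First, take a path with ${\rm ex}\le a$ whose ends are more than $100r$ from an exposed point on it. Split it at that point, and apply Lemma 9 to each half, with a dumbbell whose first loop is centered at the far end. This *closes* the path. We obtain a closed admissible walk of weight at most $\tilde O(a)$, which follows the path in each direction until it comes within $50r$ of the end.

Second, if $u$ is exposed for $h'$, then

$$
h(u)\ge-\tilde O\big(\epsilon_r+z(b^*)\big),\qquad b=B_{200r}(u).\tag{8}
$$

To see this, follow an optimal $w$-path from $u$ toward $o$, up to a point $v$ at distance about $50r$ that is exposed for $h$. This path has ${\rm ex}\le-2h(v)\lesssim\epsilon_r$. Lemma 9, with a loop centered at $u$, gives $w(Y)\le2h(u)+\tilde O(\epsilon_r)$.

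Now evaluate $w(Y)$ by (6). Small contours of $h'$ do not enclose $u$, so they contribute at least $-Cz(b)$. Large ones are bounded by Lemma 8. This proves (8).

Next we consider many paths at a larger scale $s$. Put $K=s^\kappa$ and $r=s^{1/10}$, so that $\epsilon_r=K^{-10}$. Write $h^-=\max(-h,0)$.

**Lemma 10.** *Let $P_1,\dots,P_m$ be edge-disjoint paths in a square $b$ of radius $O(s)$, each with two disjoint end portions of diameter at least $s/10$. One can choose points $u_i,v_i$ in these portions so that*

$$
\mu'({\cal E})+\sum_i[h^-(u_i)+h^-(v_i)]\lesssim mK^{-7}+z(2b)/K .
$$

*Here ${\cal E}$ consists of the contours meeting $b$ that enclose a chosen point or have diameter at least $s/K$.*

*Proof.* Take a randomly shifted grid of lines with spacing $s/20$. In each end portion choose a point within $r$ of the grid that is exposed for $h'$. A square of radius $r$ contains $O(r^2)$ chosen points. By (8), the mean of the sum is at most $\tilde O(m\epsilon_r+r^3z(2b)/s)$.

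Let $r\le\rho\le4s/K$ be dyadic, and tile the plane by squares of radius $\rho$. Contours with diameter in $[\rho/4,\rho]$ that enclose a chosen point meet one of $O(m)$ tiles near the grid. By Lemma 8 their mean measure is $\tilde O(m\epsilon_r+\rho z(2b)/s)$.

Finally, a contour of diameter at least $s/K$ meets at least $cK$ of the $O(K^4)$ tiles of radius $s/K^2$. These contours have measure $\tilde O(K^3\epsilon_r+z(2b)/K)$. Some shift of the grid does as well as the mean. ∎

Call a path *cheap at scale $s$* if it has three consecutive parts, each of diameter at least $s/10$, and a walk of diameter at least $r$ completes it to a closed admissible walk of weight at most $K^{-5}$. We require the whole walk to lie in $B_{C_0s}$, for a large constant $C_0$ depending on $\kappa$. Let $M(s)$ be the largest number of edge-disjoint cheap paths. It depends only on $w$, and $M(s)\le Cs$.

We claim that for every competitor,

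$$
z(B_s)\lesssim K^{-7}\,(1+M(s)).\tag{9}
$$

Let $s'=6^js$ with $j$ bounded. Take the maximal pieces of domain walls in $B_{3s'}$ that meet $B_{s'}$. Cut them outside $B_{2s'}$ by Lemma 10, obtaining paths $P_1,\dots,P_m$.

Suppose a contour crosses these paths $k$ times in $A$ and $k'\le1$ times in $A'$. Then $k-k'\ge|\sigma\cap A\cap B_{s'}|-1$. Also $k-k'\ge0$ unless there is a single crossing, in which case the contour belongs to ${\cal E}$. Thus (6) gives $-\sum_iw(P_i)\ge z(B_{s'})-\mu'({\cal E})$, and hence

$$
z(B_{s'})+\sum_i{\rm ex}(P_i)\lesssim mK^{-7}+z(B_{6s'})/K .
$$

A path with ${\rm ex}>K^{-6}$ absorbs its own share of the right side. Each other path has ${\rm ex}\ge-\tilde O(K^{-10})$, and closing it yields a cheap subpath. Therefore

$$
z(B_{s'})\lesssim K^{-7}M(s)+z(B_{6s'})/K .
$$

Iterating about $3/\kappa+8$ times, and using the trivial bound $z\lesssim s^2$, proves (9).

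It remains to use the cheap paths against the competitor. Let $n(s)$ be the largest $n\ge1$ with $P(M(s)\ge n)\ge1/K$, or $1$ if there is none.

**Lemma 11.** *Let $L^{\kappa^3}\le s\le L^{1/2}$. The following holds w.o.p. for every competitor and every square $b$ of radius $s$. Any nested family of contours of diameter at least $s$ meeting $b$ has measure*

$$
\lesssim K^{-2}+K^2z(b^*)/n(s).
$$

*Proof.* If $n=n(s)\le K^2$, this is Lemma 8, so assume $n>K^2$. Condition on $M(s)\ge n$, and select $n$ edge-disjoint cheap paths. Let $X$ be the middle part of a uniformly chosen one, shifted by a uniform vector in $B_{3C_0s}$. Call a property of paths *common* if $X$ has it with probability at least $2/K$.

Fix a common property, and put $m=\lceil n/K\rceil$. For some deterministic shift, with unconditional probability at least $K^{-2}$, there are $m$ edge-disjoint cheap paths whose shifted middle parts have the property.

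Minimize the average weight of the completed closed walks over all families of $m$ paths that satisfy these geometric conditions. The minimum is concave in $w$, and on ${\cal G}$ it is at least $-\tilde O(K^{-10})$. By Lemma 1 it is at most $\tilde O(K^{-3})$ w.o.p. By invariance this holds for every translate and lattice rotation of the property.

Take such a family near $b$ and cut it by Lemma 10. Applying (7) to the complementary arcs gives $\sum_iw(P_i)\lesssim mK^{-3}+z(b^*)$. By (6), this sum is at least the total, over $i$, of the measure of contours of diameter at least $s$ crossing $P_i$, minus $2\mu'({\cal E})+2z(b^*)$. Consequently:

(∗) For each translate or rotation of a common property near $b$, some path with that property is crossed by contours of diameter at least $s$ only in measure $\lesssim\omega$, where $\omega=K^{-3}+Kz(b^*)/n$.

We use only polynomially many properties, so (∗) holds for all of them at once.

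Put $\Delta=K^{1/10}$ and $s_i=s/(1000\Delta^i)$, and let $q_i$ be the probability that $X$ meets $B_{s_i}$. Then $q_0\ge c$, while edge-disjointness gives $q_i\le Cs_i/n$. So there is a first $j$ with $q_{j+1}\le q_j/100$. It is bounded by a constant, and $s_{j+1}\ge K$. For $i\le j$ we have $q_i\ge c$.

Let $\Omega_i$ be the largest measure of those contours in our family that meet one square of radius $s_i$ near $b$. The meaning of "near" is enlarged a bounded number of times below. At step $i$, a *target* is a square of radius $s_{i+1}$.

Consider step $j$ first. Let $v$ be a lattice vector of length between $s_j$ and $2s_j$, and let $v^\perp$ be its rotation by a right angle. Put 48 targets at $\alpha v+\beta v^\perp$, for integers with $\max(|\alpha|,|\beta|)=6$. With probability at least $q_j/2$, the path $X$ meets $B_{s_j}$ and misses all the targets.

On this event $X$ *blocks* some consecutive pair of targets, meaning that it meets every curve joining them within distance $3s_j$ of the center of the first. Otherwise these curves and the targets would enclose $B_{s_j}$ without meeting $X$. So blocking a pair with displacement $v$ is common, up to translation and rotation.

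Every contour of our family that meets a given square of radius $s_j$ contains such a curve for one of $O(\Delta^4)$ pairs of targets. By (∗), $\Omega_j\lesssim\Delta^4\omega$.

Now let $i<j$, and let $\rho$ be dyadic between $10s_{i+1}$ and $s_i$. Since $q_i\ge c$, some pair of targets at Euclidean distance between $\rho$ and $2\rho$ is visited by $X$ with probability at least $c\Delta^{-4}$. Visiting this pair is therefore common.

One of the four rotations of its displacement lies within $45^\circ$ of any given direction. Proceeding greedily, we can join any two points at distance $O(s_i)$ by $O(\log L)$ paths from (∗) and $O(\log L)$ targets. Take the two points on the innermost and outermost contours of the family that meet a square of radius $s_i$. Every contour between these two must meet one of the paths or targets. Hence $\Omega_i\lesssim\omega+\Omega_{i+1}$.

After the boundedly many steps, $\Omega_0\lesssim\Delta^4\omega\le K\omega$. Covering $b$ by squares of radius $s_0$ completes the proof. ∎

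*Proof of the Theorem.* Choose the dyadic $R\in[L^{\kappa^3},L^{1/2}]$ that minimizes $n(s)s^{-1-\kappa}$. Since $1\le n(s)\le Cs$, we have $R\ge L^{\kappa/3}$. For smaller dyadic $s$ in the range,

$$
n(s)\ge n(R)\,(s/R)\,R^{-\kappa}.\tag{10}
$$

Except with probability $R^{-\kappa}$, we have $M(R)\le n(R)$. Then (9) gives, for every competitor,

$$
z(B_R)\lesssim R^{-7\kappa}n(R).\tag{11}
$$

Suppose a domain wall passes through $e_0$. Put $r=R^\kappa$ and $R_0=R/\log^3L$, and choose a radius uniformly in $[R_0,2R_0]$. Follow the wall from $e_0$ in both directions to that radius. Choose points $u,v$ within $r$ of it that are exposed for $h'$ at scale $r$. Let $P$ be the part of the wall between them.

For a square $b$ of radius $O(s)$ near $u$ or $v$, with $r/4\le s\le R_0$, the mean of $z(b^*)$ is at most $\tilde O((s/R)z(B_R))$. By (8), (11) and $n(R)\le CR$, the mean of $h^-(u)+h^-(v)$ is $\tilde O(R^{-2\kappa^2})$.

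A contour separating $u$ from $v$ encloses one of them, and so has diameter at least $r/4$. Group these contours by the enclosed point and by dyadic diameter $s$, putting all diameters above $R_0$ in one group. Each group is nested. By Lemma 11, (10) and (11), each has mean measure $\tilde O(s^{-2\kappa}+R^{-4\kappa})$.

Formula (6) for $w'$ shows that $w(P)=-w'(P)$ is at most the total measure of the separating contours. So for some choice of radius, ${\rm ex}(P)\lesssim R^{-2\kappa^2}$. Closing $P$ at scale $r$ gives a closed admissible walk through $e_0$ of weight at most $t=R^{-\kappa^2}$.

The existence of such a walk depends only on $w$. If it exists, lowering $w_{e_0}$ by $2t$ makes its weight at most $-t$, so the lowered weights do not belong to ${\cal G}$.

The lowering changes the law of $w$ by $O(t)$ in total variation, for two reasons. Shifting the density $\phi(|w_{e_0}|)$ costs $O(t)$. Stability is lost only if some cycle through $e_0$ has weight below $2t$. The least such weight is the distance from $J_{e_0}$ to a threshold determined by the other bonds, so this too has probability $O(t)$.

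The walk therefore exists with probability at most $Ct+P({\cal G}^c)$. Altogether the probability of a wall through $e_0$ is at most $CR^{-\kappa^2}$. This proves the Theorem with $\lambda=\kappa^3/3$. ∎

The Theorem answers both questions left open in Ref. [3]. Boundary conditions correlated with the bulk produce no new ground states. Also, in all but a fraction $O(L^{-\lambda})$ of samples, no boundary condition at all sends a wall through the center. The average over boundary conditions in a typical sample is thus exactly zero, and the disorder average comes entirely from rare samples.

Several ideas in the proof come from earlier work. Cutting domain walls with low energy connections goes back to the rungs of Newman and Stein [5]. The exploration is the loop contracting walk of Ray and Sen [12], here with correlated weights in the two directions. Combining time reversal with unit flows follows Sabot's treatment of Dirichlet environments [15]. The reflection argument in Lemma 4 and the iteration leading to (9) are standard devices of potential theory. What we claim as new is the Theorem; the auxiliary results are proved so that the argument is self-contained.

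For the disordered ferromagnet, the corresponding statement is the absence of bigeodesics, which was announced recently [16]. We do not use it. In that model each domain wall can be treated by itself, whereas in a spin glass many walls can support each other, and this is the difficulty that Lemmas 10 and 11 address.

Our $\lambda$ is very small, and we have not related it to the fractal dimension of a domain wall. It would be interesting to know whether the worst boundary condition has the same exponent as the random changes studied in Ref. [3]. The proof does not cover $\pm J$ interactions, positive temperature, or three dimensions.

**References**

[1] G. Parisi, Phys. Rev. Lett. **43**, 1754 (1979).

[2] D. S. Fisher and D. A. Huse, Phys. Rev. Lett. **56**, 1601 (1986).

[3] M. Palassini and A. P. Young, Phys. Rev. B **60**, R9919 (1999); cond-mat/9904206.

[4] A. A. Middleton, Phys. Rev. Lett. **83**, 1672 (1999); A. K. Hartmann and A. P. Young, arXiv:2303.16192.

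[5] C. M. Newman and D. L. Stein, Phys. Rev. Lett. **84**, 3966 (2000); Commun. Math. Phys. **224**, 205 (2001).

[6] C. M. Newman and D. L. Stein, arXiv:2510.27507.

[7] L.-P. Arguin, M. Damron, C. M. Newman and D. L. Stein, Commun. Math. Phys. **300**, 641 (2010).

[8] L.-P. Arguin and M. Damron, Ann. Inst. H. Poincaré Probab. Stat. **50**, 28 (2014).

[9] I. Bieche, R. Maynard, R. Rammal and J. P. Uhry, J. Phys. A **13**, 2553 (1980). Joins and their odd cuts are due to J. Edmonds and E. L. Johnson, Math. Program. **5**, 88 (1973). Our reference state is the extended ground state of C. K. Thomas and A. A. Middleton, arXiv:0706.2866.

[10] A. Prékopa, Acta Sci. Math. (Szeged) **34**, 335 (1973).

[11] Y. J. Chu and T. H. Liu, Sci. Sinica **14**, 1396 (1965); J. Edmonds, J. Res. Natl. Bur. Stand. **71B**, 233 (1967).

[12] G. Ray and A. Sen, arXiv:2401.13238.

[13] R. O'Donnell and R. A. Servedio, SIAM J. Comput. **37**, 827 (2007); O. Schramm and J. E. Steif, Ann. Math. **171**, 619 (2010).

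[14] A. Sebő, J. Combin. Theory Ser. B **49**, 10 (1990).

[15] C. Sabot, Probab. Theory Relat. Fields **151**, 297 (2011).

[16] OpenAI, *No bigeodesics in planar first-passage percolation*, preprint (2026), github.com/openai/math.
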